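\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\anyA}{\cA^{\circ}_{n,m}(\cT)}
\newcommand{\vv}[1]{\mathbf{#1}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\eop}{\hfill$\boxtimes$\par\medskip}

\begin{document}

\title{Zero-full laws for systems of linear forms:\\ all Hausdorff measures and a sharp\\ condition on the targets}
\author{Claude}
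\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a function $\psi:\N\to[0,\infty)$ and a real number $\gamma$, and consider those $x\in[0,1]$ for which
\begin{equation}\label{e:one}
|qx+p-\gamma|<\psi(q)
\end{equation}
has infinitely many solutions $(p,q)\in\Z\times\N$. When $\gamma=0$, Cassels \cite{Cas} showed that they form a set of Lebesgue measure $0$ or $1$, whatever $\psi$ may be. Gallagher \cite{Gal} did the same for coprime solutions. Beresnevich and Velani \cite[Theorem~1]{BV08} extended both laws to systems of linear forms, and weighted and multiplicative versions followed in \cite{BHaV,Li}. The homogeneous theory now also has explicit criteria \cite{PV,KM,Ram22}, which the mass transference principle \cite{BV06,AB} carries over to Hausdorff measures.

These zero-one laws rest on the ergodicity of the maps $x\mapsto \ell x$, and the argument breaks down once the target is moved away from the origin. Partial substitutes are given in \cite{Ram17,BHV}, and the zero-one law for (\ref{e:one}) is recorded as a problem in \cite[Remark~1.4]{LTZ}. Inhomogeneous series criteria are known in certain higher-dimensional cases, see for instance \cite{HR,AHR}, and a sufficient condition for full measure in (\ref{e:one}) has been announced in \cite{OAI}. However, no criterion involving $\psi$ alone can cover every case. Indeed, by \cite{KM} and the counterexamples of He and Liao \cite{HL}, a single $\psi$ can give measure one in the coprime problem for $\gamma=0$ and measure zero for another $\gamma$. (See \cite{LTZ} for an account of independent counterexamples by Hauke-Treuer, Maynard and Pollington.)

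In this note we determine how far the dichotomy of \cite{BV08} extends. It holds for every Hausdorff measure, with or without coprimality, and for targets of any position and shape, provided that their complexity grows at most polynomially. No faster growth can be allowed.

Let $n,m\ge1$ and put $k=nm$. We identify $\T^k=\R^k/\Z^k$ with the real $n\times m$ matrices modulo one. The symbol $|\cdot|$ stands for the supremum norm of a vector or matrix and for the Lebesgue measure of a set. Balls are open and are taken in the supremum norm, and $\Delta(S,\delta)$ is the open $\delta$-neighbourhood of $S$. A \emph{family of targets} $\cT=(T_{\vv q})$ assigns to each non-zero row $\vv q\in\Z^n$ a bounded open set $T_{\vv q}\subset\R^m$, possibly empty. We write $\cA_{n,m}(\cT)$ for the set of $\vv X\in\T^k$ for which
\begin{equation}\label{e:main}
\vv q\vv X+\vv p\in T_{\vv q}
\end{equation}
has infinitely many solutions $(\vv p,\vv q)$ with $\vv p\in\Z^m$. Counting only the solutions with $\gcd(\vv p,\vv q)=1$ gives $\cA'_{n,m}(\cT)$. Counting only those with $\gcd(p_i,\vv q)=1$ for all $i$ gives $\cA''_{n,m}(\cT)$. As in \cite{BV08}, $\anyA$ means any one of the three sets, and we call $\vv p$ \emph{admissible} for $\vv q$ if it meets the corresponding requirement. Put
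$$
A^\circ(\vv q):=\{\vv X\in\T^k:\text{(\ref{e:main}) holds for some admissible }\vv p\}.
$$
For $j\ge1$ let
$$
Q_j:=2^{2^j},\qquad \cQ_j:=\{\vv q\in\Z^n:Q_j\le|\vv q|<Q_j^2\},\qquad
E_j^\circ:=\bigcup_{\vv q\in\cQ_j}A^\circ(\vv q).
$$
The sets $E_j^\circ$ are open and $\anyA=\limsup_j E_j^\circ$.

We say that $\cT$ is \emph{tame} if, for some $\tau>0$,
\begin{equation}\label{e:tame}
\sum_{\vv q\ne\vv0}\big|\Delta(\partial T_{\vv q},|\vv q|^{-\tau})\big|<\infty .
\end{equation}
For a convex set $S\subset\R^m$ of diameter at most $R$ we have $|\Delta(\partial S,\delta)|\ll_m R^{m-1}\delta$ when $\delta\le1\le R$. Hence $\cT$ is tame whenever, for some fixed $C$, each $\partial T_{\vv q}$ is covered by the boundaries of $O(|\vv q|^C)$ convex sets of diameter $O(|\vv q|^C)$. Moreover, $A^\circ(\vv q)$ depends only on $T_{\vv q}+\gcd(\vv q)\Z^m$. So any side of a box that is longer than $2|\vv q|$ may be cut down to that length, and the hyperbolic regions $\prod_i|y_i-\gamma_i|<\Psi(\vv q)$ may be truncated likewise. Thus the targets of ordinary, weighted and multiplicative approximation are all covered, with arbitrary error functions and arbitrary centres. So are unions of polynomially many of them.

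A \emph{dimension function} is a continuous non-decreasing $f:(0,\infty)\to(0,\infty)$ with $f(r)\to0$ as $r\to0$. The Hausdorff content $\cH^f_\infty(S)$ is the infimum of $\sum f(r_i)$ over all countable covers of $S$ by balls of radii $r_i$. Requiring $r_i\le\rho$ and letting $\rho\to0$ gives the Hausdorff measure $\cH^f(S)$. When $f(r)=r^s$ we write $\cH^s_\infty$ and $\cH^s$.

\begin{theorem}\label{t1}
Let $n,m\ge1$, let $\cT$ be tame and let $f$ be any dimension function. Then for every ball $B\subset\T^k$,
$$
\cH^f\big(B\cap\anyA\big)=
\begin{cases}
0&\text{if }\ \sum_{j}\cH^f_\infty(E^\circ_j)<\infty,\\[1ex]
\cH^f(B)&\text{if }\ \sum_{j}\cH^f_\infty(E^\circ_j)=\infty.
\end{cases}
$$
In particular, $|\anyA|$ is $0$ or $1$ according as $\sum_j|E_j^\circ|$ converges or diverges.
\end{theorem}

So, once the denominators are grouped into the blocks $\cQ_j$, the Borel--Cantelli lemma has a converse that needs no independence hypothesis. Nothing is assumed about the monotonicity of the targets or of $r^{-k}f(r)$.

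\begin{corollary}\label{c1}
Let $\Psi:\Z^n\to[0,\infty)$ and $\bg_{\vv q}\in\R^m$ be arbitrary. Each of the three sets defined by the inequality $|\vv q\vv X+\vv p-\bg_{\vv q}|<\Psi(\vv q)$ has $\cH^f$-measure $0$ or $\cH^f(\T^k)$, for every dimension function $f$.
\end{corollary}

The theorem of Beresnevich and Velani is the case $\bg_{\vv q}=\vv0$, $f(r)=r^k$ of the corollary. One might hope to remove tameness from Theorem~\ref{t1} altogether. Our second result shows that this is impossible and locates the threshold.

\begin{theorem}\label{t2}
Let $n,m\ge1$, let $m(n-1)<s\le nm$ and let $K:\N\to\N$ be non-decreasing. For each of the three sets, the following are equivalent.
\begin{itemize}
\item[\rm(i)] $\cH^s(\anyA)\in\{0,\cH^s(\T^k)\}$ whenever each $T_{\vv q}$ is a union of at most $K(|\vv q|)$ balls.
\item[\rm(ii)] $K(q)=O(q^C)$ for some $C$.
\end{itemize}
\end{theorem}

The case $s=nm$ is that of Lebesgue measure. For $s\le m(n-1)$ no restriction on the targets is needed, see \S\ref{s:further}.

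The proof of Theorem~\ref{t1} uses no expanding maps. It uses rational translations, which already appear in one step of Gallagher's argument, and averages them with von Mangoldt weights. The identity $\sum_{d\mid q}\Lambda(d)=\log q$ is then applied twice, once to denominators and once to Fourier frequencies. Divisors are weighted in the same way, for a different purpose, in \cite{ABL}. Both theorems were also guided by an analogy with the approximation of Boolean functions by unions of subcubes, studied by Blais and Tan \cite{BT}. There, counting the directions in which a set is invariant gives the obstruction, and random coverings give the examples.

\section{Auxiliary results}

The first two lemmas concern translations, and the other two concern Hausdorff measures.

For non-zero $\vv a,\vv q\in\Z^n$, write $\vv a\mid\vv q$ if $\vv q=t\vv a$ with $t\in\N$. Define
$$
\Lambda(\vv a):=
\begin{cases}
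\log|\vv a|&\text{if }\gcd(\vv a)=1,\\
\log\ell&\text{if }\gcd(\vv a)=\ell^e\text{ with $\ell$ prime and }e\ge1,\\
0&\text{otherwise.}
\end{cases}
$$
If $\vv q=g\vv v$ with $g=\gcd(\vv q)$, then the divisors of $\vv q$ are the vectors $d\vv v$ with $d\mid g$. Therefore
\begin{equation}\label{e:vm}
\sum_{\vv a\mid\vv q}\Lambda(\vv a)=\log|\vv v|+\log g=\log|\vv q| .
\end{equation}
The map $\vv X\mapsto\vv a\vv X$ is a continuous homomorphism of $\T^k$ onto $\T^m$, and so it preserves Lebesgue measure. Let $G_{\vv a}$ be its kernel and let $\nu_{\vv a}$ be the Haar probability measure on $G_{\vv a}$.

Given $z\ge2$, write $\vv a\prec_z\vv q$ if $\vv q=t\vv a$ with $t\in\N$ and either $\gcd(\vv a)=1$, or $\gcd(\vv a)$ is a power of a prime $\ell$ such that $\ell>z$ or $\ell\mid t$. This removes from (\ref{e:vm}) at most one non-zero term for each prime $\ell\le z$. Hence
\begin{equation}\label{e:vm2}
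\sum_{\vv a\prec_z\vv q}\Lambda(\vv a)\ge\log|\vv q|-z\log z .
\end{equation}

\begin{lemma}\label{l:inv}
If $\vv a\prec_z\vv q$ and $\vv X\in A^\circ(\vv q)$, then
$$
\nu_{\vv a}\{\vv Y:\vv X+\vv Y\notin A^\circ(\vv q)\}\le m/z .
$$
\end{lemma}

\pf Write $\vv q=t\vv a$ and $d=\gcd(\vv a)$, so that $\gcd(\vv q)=td$. Fix a real representative of $\vv X$ and an admissible $\vv p$ satisfying (\ref{e:main}). For a real representative of $\vv Y\in G_{\vv a}$, the vector $\vv s=\vv a\vv Y$ is integral and
$$
\vv q(\vv X+\vv Y)+(\vv p-t\vv s)=\vv q\vv X+\vv p\in T_{\vv q}.
$$
It remains to decide when $\vv p-t\vv s$ is admissible. Admissibility consists of a separate condition modulo each prime factor of $td$, and the residues modulo primes dividing $t$ have not changed. So there is nothing to prove unless $d$ is a power of a prime $\ell\nmid t$, and then $\ell>z$. The map $\vv Y\mapsto\vv s\bmod d$ is a well defined continuous homomorphism of $G_{\vv a}$ onto $(\Z/d\Z)^m$. Thus $\vv p-t\vv s$ is uniformly distributed modulo $\ell$. With probability at least $1-m/\ell$ none of its coordinates is divisible by $\ell$, and in that case it is admissible. \eop

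The next lemma is the central estimate. As usual, $cB$ is the ball concentric with $B$ and $c$ times as large.

\begin{lemma}\label{l:key}
Let $F\subset\T^k$ be a Borel set with $|F|>0$, let $C\ge1$ and put $\delta_j=Q_j^{-C}$. For each $j\ge1$ and each non-zero $\vv a\in\Z^n$, let $\cG_{j,\vv a}$ be a collection of disjoint balls $B$, with radii in $[\delta_j,\frac14]$, such that
\begin{equation}\label{e:small}
\int|F\cap(B+\vv Y)|\,d\nu_{\vv a}(\vv Y)\le2^{-k-1}|F|\,|B| .
\end{equation}
Then
$$
\sum_{j\ge1}\ \sum_{\vv a}\frac{\Lambda(\vv a)}{\log Q_j}\sum_{B\in\cG_{j,\vv a}}|B|\ \le\ \frac{2^{k+5}C}{|F|}.
$$
\end{lemma}

\pf Let $\chi$ be the characteristic function of $F$ and put $u_{\vv a}(\vv X)=\int\chi(\vv X+\vv Y)\,d\nu_{\vv a}(\vv Y)$. Let $u_{j,\vv a}(\vv X)$ be the mean of $u_{\vv a}$ over $B(\vv X,\delta_j/2)$. For $B\in\cG_{j,\vv a}$, (\ref{e:small}) gives
$$
\int_{\frac12B}u_{j,\vv a}\le\int_Bu_{\vv a}\le\tfrac12|F|\,|\tfrac12B| .
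$$
By the Cauchy--Schwarz inequality, $\int_{\frac12B}(u_{j,\vv a}-|F|)^2\ge2^{-k-2}|F|^2|B|$. The balls are disjoint, so
\begin{equation}\label{e:cs}
\sum_{B\in\cG_{j,\vv a}}|B|\le\frac{2^{k+2}}{|F|^2}\int_{\T^k}(u_{j,\vv a}-|F|)^2 .
\end{equation}

The characters of $\T^k$ are indexed by the integer $n\times m$ matrices $\vv N$. Those that are trivial on $G_{\vv a}$ factor through $\vv X\mapsto\vv a\vv X$, and so they form the set $G_{\vv a}^\perp=\{\vv a^{T}\vv h:\vv h\in\Z^m\}$. Averaging over $G_{\vv a}$ keeps the Fourier coefficients indexed by $G_{\vv a}^\perp$ and removes the others. Averaging over a cube of side $\delta_j$ multiplies the coefficient at $\vv N\neq\vv0$ by a number of modulus at most $\min\{1,(\delta_j|\vv N|)^{-1}\}$. By Parseval's identity,
\begin{equation}\label{e:par}
\int_{\T^k}(u_{j,\vv a}-|F|)^2\le\sum_{\vv0\ne\vv N\in G_{\vv a}^\perp}|\widehat\chi(\vv N)|^2\min\{1,(\delta_j|\vv N|)^{-2}\}.
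\end{equation}

Fix $\vv N\ne\vv0$ and a non-zero column $\vv c^T$ of $\vv N$. If $\vv N\in G_{\vv a}^\perp$, then $\vv a$ divides $\vv c$ or $-\vv c$. By (\ref{e:vm}), the sum of $\Lambda(\vv a)$ over such $\vv a$ is at most $2\log|\vv N|$. Now multiply (\ref{e:par}) by $\Lambda(\vv a)/\log Q_j$ and sum over $j$ and $\vv a$. With $x=\log|\vv N|$ and $x_j=C\log Q_j$, the total coefficient of $|\widehat\chi(\vv N)|^2$ is at most
\begin{equation}\label{e:coef}
2C\sum_{j\ge1}\frac{x}{x_j}\min\{1,e^{2(x_j-x)}\}.
\end{equation}
Here $x_{j+1}=2x_j$ and $x_1>1$. The terms of the sum with $x_j\ge x$ add up to at most $2$. If $x_j<x$, then $x/x_j\le e^{x-x_j}$, so the $j$th term is at most $e^{x_j-x}$. Since the $x_j$ are more than $1$ apart, these terms also add up to at most $2$. Thus (\ref{e:coef}) is at most $8C$. The lemma follows from (\ref{e:cs}) and $\sum|\widehat\chi(\vv N)|^2=|F|$. \eop

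For the rest of this section, $f$ is a dimension function such that
\begin{equation}\label{e:f}
\text{either}\quad f(r)=r^k\quad\text{or}\quad r^{-k}f(r)\to\infty\ \text{ as }r\to0 .
\end{equation}
Fix $c_0>0$ such that $c_0|B(\vv X,r)|\le f(r)$ for all $r>0$. An \emph{$f$-measure} is an absolutely continuous Borel measure $\mu$ on $\T^k$ with $\mu(B(\vv X,r))\le f(r)$ for all $\vv X$ and $r$. For a Borel set $S$ let
$$
\kappa(S):=\sup\{\mu(S):\mu\text{ is an $f$-measure}\}.
$$
The set function $\kappa$ is monotone, countably subadditive and translation invariant. It vanishes on Lebesgue null sets, and
\begin{equation}\label{e:kappa}
c_0|S|\le\kappa(S)\le\cH^f_\infty(S)\le f(1).
\end{equation}
We need the following form of Frostman's lemma (compare \cite[Chapter~8]{Mat}). Dyadic cubes are half-open subcubes of $[0,1)^k$, and $s(I)$ is the side of $I$.

\begin{lemma}\label{l:fro}
If $U\subset\T^k$ is open, then $\cH^f_\infty(U)\le5^k\kappa(U)$.
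\end{lemma}

\pf Call a dyadic side length $r$ \emph{good} if $f(r')/r'^k\ge f(r)/r^k$ for all smaller dyadic side lengths $r'$. By (\ref{e:f}) there are arbitrarily small good lengths. So $U$ is a disjoint union of dyadic cubes $I_1,I_2,\dots$ with good sides. Start with the zero measure. At step $i$, add the largest non-negative multiple of Lebesgue measure on $I_i$ that keeps the mass of every dyadic cube $I\supset I_i$ at most $f(s(I))$. Let $\mu$ be the resulting measure on $U$.

A dyadic cube $I$ either contains every $I_i$ that it meets or lies inside some $I_i$. In both cases $\mu(I)\le f(s(I))$: in the first by construction, and in the second because $s(I_i)$ is good. Each $I_i$ lies in a dyadic cube for which equality holds. The maximal cubes with equality are therefore disjoint and cover $U$, and so $\mu(U)\ge\cH^f_\infty(U)$. Finally, a ball of radius $r$ is covered by $5^k$ dyadic cubes of side at most $r$. Hence $5^{-k}\mu$ is an $f$-measure. \eop

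The last lemma is a form of the mass transference principle \cite{BV06} for open sets. Results of this kind are due to Koivusalo and Rams \cite{KR}, Zhong \cite{Zh}, Eriksson-Bique \cite{EB} and He \cite{He}. We include a short proof of the version that we use.

\begin{lemma}\label{l:mtp}
Let $c>0$ and let $O_1,O_2,\ldots\subset\T^k$ be open. Suppose that, for each $J$, almost every point lies in arbitrarily small balls $B$ with $\kappa(B\cap O_J)\ge c|B|$. Then $E=\bigcap_JO_J$ satisfies $\cH^f(B_0\cap E)=\cH^f(B_0)$ for every ball $B_0$.
\end{lemma}

\pf If $f(r)=r^k$, then every $f$-measure has density at most $1$, and so $\kappa(S)\le|S|$. By the Lebesgue density theorem each $O_J$ has full measure, and hence so does $E$.

Now let $r^{-k}f(r)\to\infty$. Suppose for a contradiction that $\cH^f(B_0\cap E)<\infty$. Taking a sufficiently fine cover, we find balls $D_i=B(\vv X_i,r_i)$ that cover $B_0\cap E$ and satisfy
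$$
\sum_if(r_i)<\infty,\qquad\sum_i|D_i|<|B_0| .
$$
The set $Z=B_0\setminus\bigcup_iD_i$ is relatively closed in $B_0$ and has positive measure. Let $\omega$ be the finite measure that puts mass $f(r_i)$ at $\vv X_i$ for each $i$. As $\omega$ is singular, $\omega(B(\vv X,r))=o(r^k)$ as $r\to0$ for almost every $\vv X$. Also, almost every $\vv X$ lies in only finitely many of the balls $2D_i$ and on the boundary of no $D_i$.

Let $\vv X\in Z$ have these properties and let $r$ be small. Then $B(\vv X,r)\subset B_0$, and any $D_i$ meeting $B(\vv X,r)$ has $\vv X\notin2D_i$. For such $i$ we get $2r_i\le|\vv X-\vv X_i|<r+r_i$, whence $\vv X_i\in B(\vv X,2r)$. Therefore
$$
\kappa\big(B(\vv X,r)\setminus Z\big)\le\omega\big(B(\vv X,2r)\big)=o(r^k).
$$
By the hypothesis and subadditivity, for each $J$ almost every $\vv X\in Z$ lies in arbitrarily small balls $B$ with $\kappa(B\cap O_J\cap Z)>0$. For these balls $|B\cap O_J\cap Z|>0$.

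Let $Z^*$ be the set of points of $Z$ all of whose neighbourhoods meet $Z$ in positive measure. It is relatively closed in $B_0$, and $|Z\setminus Z^*|=0$. So $Z^*$ is a non-empty locally compact space. By the previous paragraph, every open set that meets $Z^*$ meets $O_J\cap Z$ in positive measure, and so meets $O_J\cap Z^*$. Thus each $O_J\cap Z^*$ is open and dense in $Z^*$. Baire's theorem gives a point of $E\cap Z^*$. This is impossible, since the $D_i$ cover $B_0\cap E$. \eop

\section{Proof of Theorem \ref{t1}}

If $\sum_j\cH^f_\infty(E_j^\circ)$ converges, then $\anyA$ has content zero by subadditivity. Since $f$ is positive and non-decreasing, this forces $\cH^f(\anyA)=0$. From now on assume that the series diverges.

Suppose that $r^{-k}f(r)$ does not tend to infinity. Then $\cH^f$ is a finite translation invariant Borel measure on $\T^k$, and so it equals $c\,|\cdot|$ for some $c\ge0$. In this case
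$$
\cH^f_\infty(E_j^\circ)\le c\,|E_j^\circ|\qquad\text{and}\qquad|E_j^\circ|\le2^k\cH^k_\infty(E_j^\circ),
$$
and the assertion for $f$ follows from the one for $r^k$. The second inequality also yields the divergence half of the last sentence of the theorem, the other half being the Borel--Cantelli lemma.

We may therefore assume (\ref{e:f}). Put $O_J=\bigcup_{j\ge J}E_j^\circ$, so that $\anyA=\bigcap_JO_J$. By Lemma~\ref{l:mtp}, it is enough to prove the following.

\begin{theorem}\label{t3}
Let $\cT$ be tame, let $f$ satisfy $(\ref{e:f})$ and suppose that $\sum_j\cH^f_\infty(E_j^\circ)=\infty$. Then, for each $J$, almost every point of $\T^k$ lies in arbitrarily small balls $B$ with
\begin{equation}\label{e:rich}
\kappa(B\cap O_J)\ge\tfrac14c_0|B| .
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{t3}}

Fix $J$ and a dyadic length $\rho\le\frac14$. Let $F$ be the complement of the union of all balls of radius at most $\rho$ that satisfy (\ref{e:rich}). We must show that the closed set $F$ is null. Assume that $|F|>0$. Fix an integer $C\ge2\tau+2+n$, with $\tau$ as in (\ref{e:tame}), and put
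$$
z:=2^{k+2}m/|F|,\qquad\delta_j:=Q_j^{-C}.
$$
The choice of $C$ ensures that
\begin{equation}\label{e:delta}
2n|\vv q|\,\delta_j\le|\vv q|^{-\tau}\qquad(\vv q\in\cQ_j).
\end{equation}
We consider only those $j\ge J$ for which $2\delta_j\le\rho$ and $z\log z\le\frac12\log Q_j$. This omits finitely many $j$. Define
$$
U_{j,\vv a}:=\bigcup_{\vv q\in\cQ_j,\ \vv a\prec_z\vv q}A^\circ(\vv q)\ \subset\ O_J .
$$
By (\ref{e:vm2}), for each $\vv X\in E_j^\circ$ the sum of $\Lambda(\vv a)$ over those $\vv a$ with $\vv X\in U_{j,\vv a}$ is at least $\frac12\log Q_j$. Integrating against an arbitrary $f$-measure, we obtain
\begin{equation}\label{e:split}
\kappa(E_j^\circ)\le2\sum_{\vv a}\frac{\Lambda(\vv a)}{\log Q_j}\,\kappa(U_{j,\vv a}).
\end{equation}

Fix $j$ and $\vv a$ for the moment and write $U=U_{j,\vv a}$. Call a dyadic cube $I$ \emph{heavy} if
$$
2\delta_j\le s(I)\le\rho\qquad\text{and}\qquad\kappa(I\cap U)\ge c_0|I| .
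$$
The interiors of the maximal heavy cubes are disjoint balls with radii in $[\delta_j,\frac14]$. Let $\cG_{j,\vv a}$ be the collection of these balls.

\bigskip

\noindent\textbf{Translates of heavy cubes\,:} Let $I$ be heavy, with interior $B$. Choose an $f$-measure $\mu$ with $\mu(I\cap U)\ge\frac12c_0|I|$. By Lemma~\ref{l:inv} and Fubini's theorem,
$$
\int\mu\{\vv X\in I\cap U:\vv X+\vv Y\notin U\}\,d\nu_{\vv a}(\vv Y)\le\frac mz\,\mu(I\cap U).
$$
So, outside a set of $\vv Y$ of $\nu_{\vv a}$-measure at most $2m/z$, the integrand is at most $\frac12\mu(I\cap U)$. For such $\vv Y$,
$$
\kappa\big((B+\vv Y)\cap U\big)=\kappa\big(I\cap(U-\vv Y)\big)\ge\tfrac12\mu(I\cap U)\ge\tfrac14c_0|B| .
$$
Then $B+\vv Y$ satisfies (\ref{e:rich}) and is disjoint from $F$. Since $2m/z=2^{-k-1}|F|$, the ball $B$ satisfies (\ref{e:small}). Lemma~\ref{l:key} now gives
\begin{equation}\label{e:heavy}
\sum_j\sum_{\vv a}\frac{\Lambda(\vv a)}{\log Q_j}\sum_{B\in\cG_{j,\vv a}}|B|<\infty .
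\end{equation}

\bigskip

\noindent\textbf{An upper bound for $\kappa(U)$\,:} Let $I$ be a maximal heavy cube. If $s(I)<\rho$, then its parent is not heavy and $\kappa(I\cap U)\le2^kc_0|I|$. If $s(I)=\rho$, then $\kappa(I\cap U)\le f(1)\rho^{-k}|I|$ by (\ref{e:kappa}). In either case $\kappa(I\cap U)\le c_1|I|$, with $c_1$ independent of $j$ and $\vv a$.

The rest of $U$ is covered by the dyadic cubes $I$ of side $2\delta_j$ that meet $U$ and are not heavy. For these, $\kappa(I\cap U)<c_0|I|$, and so $I\not\subset U$ by (\ref{e:kappa}). Hence there is a $\vv q\in\cQ_j$ with $\vv a\mid\vv q$ such that $I$ meets both $A^\circ(\vv q)$ and its complement. For some admissible $\vv p$, the convex set $\vv qI+\vv p$ then meets both $T_{\vv q}$ and its complement, and so it meets $\partial T_{\vv q}$. By (\ref{e:delta}),
$$
\vv qI+\vv p\subset\Delta(\partial T_{\vv q},|\vv q|^{-\tau}).
$$
Let $\ve(\vv q)$ be the measure of the set on the right. Its image in $\T^m$ has measure at most $\ve(\vv q)$, and $\vv X\mapsto\vv q\vv X$ preserves measure. So the cubes associated with a given $\vv q$ have total measure at most $\ve(\vv q)$. By subadditivity,
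\begin{equation}\label{e:upper}
\kappa(U_{j,\vv a})\le c_1\sum_{B\in\cG_{j,\vv a}}|B|+c_0\sum_{\vv q\in\cQ_j,\ \vv a\mid\vv q}\ve(\vv q).
\end{equation}

\bigskip

\noindent\textbf{Summation\,:} Insert (\ref{e:upper}) in (\ref{e:split}). Using (\ref{e:vm}) and $\log|\vv q|<2\log Q_j$, we find that
$$
\kappa(E_j^\circ)\le2c_1\sum_{\vv a}\frac{\Lambda(\vv a)}{\log Q_j}\sum_{B\in\cG_{j,\vv a}}|B|+4c_0\sum_{\vv q\in\cQ_j}\ve(\vv q).
$$
The right hand side is summable over $j$, by (\ref{e:heavy}) and (\ref{e:tame}). Lemma~\ref{l:fro} then shows that $\sum_j\cH^f_\infty(E_j^\circ)$ converges, contrary to the hypothesis. This proves Theorem~\ref{t3}, and with it Theorem~\ref{t1}. \eop

\section{Proof of Theorem \ref{t2}}

If (ii) holds, then the family is tame once the large balls have been cut down as in the introduction. So (i) follows from Theorem~\ref{t1}.

For the converse we approximate a given region by a union of sets with small periods. Like Rudin's example of divergent Riemann sums \cite{Rud}, the construction exploits the independence of distinct primes. The random covering step is in the spirit of \cite{BT}. Write $\Gamma_N=(N^{-1}\Z/\Z)^m\subset\T^m$. The \emph{cell} of a point of $\Gamma_N$ is the closed cube of side $1/N$ centred at that point.

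\begin{lemma}\label{l:nik}
Let $W\subset\T^m$ be a finite union of closed cubes and let $0<\ve<1$. There is an $L\in\N$ with the following property. For any distinct primes $\ell_1,\dots,\ell_L$ with product $N$, there are sets $S_i\subset\Gamma_N$ with $S_i+\Gamma_{\ell_i}=S_i$ whose union differs from $W\cap\Gamma_N$ in at most $\ve N^m$ points.
\end{lemma}

\pf Put $\eta=\ve/3$. Choose an integer $M\ge2$ with $|\Delta(\partial W,2/M)|\le\eta$, and then $L$ with
$$
2^L\ge M\qquad\text{and}\qquad(1-\eta^{M^m-1})^L\le\eta .
$$
Partition $\T^m$ into $M^m$ half-open cubes of side $1/M$, which we regard as letters. Every $\vv x\in\Gamma_N$ is uniquely a sum $\vv x_1+\dots+\vv x_L$ with $\vv x_i\in\Gamma_{\ell_i}$. Let $w(\vv x)$ be the word of length $L$ whose $i$th letter is the cube containing $\vv x_i$.

Mark each word of length $L$ independently with probability $\eta$. Say that $\vv x$ is \emph{$i$-free} if every word that differs from $w(\vv x)$ in the $i$th letter, and only there, is marked. For fixed $\vv x$ these $L$ events concern disjoint sets of words. So they are independent, and each has probability $\eta^{M^m-1}$. Call $\vv x$ \emph{exceptional} if $w(\vv x)$ is marked or if $\vv x$ is $i$-free for no $i$. This has probability at most $2\eta$, and we fix a marking with at most $2\eta N^m$ exceptional points.

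Let $S_i$ be the union of the cosets $\vv x+\Gamma_{\ell_i}$ over all $i$-free $\vv x\in W\cap\Gamma_N$. Every non-exceptional point of $W\cap\Gamma_N$ lies in some $S_i$. Conversely, let $\vv y\in\vv x+\Gamma_{\ell_i}$ be non-exceptional, where $\vv x\in W$ is $i$-free. The word $w(\vv y)$ is unmarked and agrees with $w(\vv x)$ outside the $i$th letter. Hence $w(\vv y)=w(\vv x)$, and so $\vv y-\vv x=\vv y_i-\vv x_i$ has norm less than $1/M$. If $\vv y\notin W$, then its cell lies in $\Delta(\partial W,2/M)$, since $N\ge M$. There are at most $\eta N^m$ such points. \eop

Now suppose that (ii) fails, and put $\sigma=s-m(n-1)\in(0,m]$.

\bigskip

\noindent\textbf{The construction\,:} We define sets $W_t\subset\T^m$, each a union of $R_t$ disjoint closed cubes of side $b_t$. Start with $W_0=[\frac14,\frac34]^m$, $R_0=1$ and $b_0=\frac12$. Given $W_{t-1}$, put $\eta_t=2^{-t-1}$ and let $L$ be given by Lemma~\ref{l:nik} for $W=W_{t-1}$ and $\ve=\frac12\eta_tb_{t-1}^m$. As (ii) fails, there are arbitrarily large $P$ with $K(P)\ge(2P)^{Lm}$. Take such a $P$, larger than $8$ and than all primes used so far, and so large that $(P,2P)$ contains $L$ primes $\ell_1,\dots,\ell_L$. Let $N_t$ be their product, let $S_i$ be the sets of the lemma and let $S$ be their union.

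Put $V=(b_{t-1}N_t)^m$ and $M_t=\lfloor(1-\eta_t)V\rfloor+1$. As $P\to\infty$, each cube of $W_{t-1}$ contains $(1+o(1))V$ points of $\Gamma_{N_t}$ and $(1+o(1))V$ whole cells. Also $\ve N_t^m=\frac12\eta_tV$. So, if $P$ is large enough, then $V\ge1$, $\#S\le(1+\eta_t)R_{t-1}V$, and in each cube of $W_{t-1}$ we can \emph{select} $M_t$ points of $S$ whose cells lie in that cube. There are $R_t=R_{t-1}M_t$ selected points, and
\begin{equation}\label{e:waste}
\#\{\text{unselected points of }S\}\le2\eta_tR_{t-1}V\le3\eta_tR_t .
\end{equation}
Define $b_t$ by $M_tb_t^\sigma=(1-\eta_t)b_{t-1}^\sigma$. Let $W_t$ be the union of the closed cubes of side $b_t$ centred at the selected points. Since $b_t^\sigma<b_{t-1}^\sigma/V\le N_t^{-\sigma}$, each of these cubes lies in the interior of its cell. Hence they are disjoint and lie in the interior of $W_{t-1}$. Moreover,
\begin{equation}\label{e:size}
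R_tb_t^\sigma=2^{-\sigma}\prod_{i=1}^t(1-\eta_i)\asymp1 .
\end{equation}

For $\vv q=(\ell_i,0,\dots,0)$, let $T_{\vv q}$ be the union of the balls $B(\ell_i\vv y,\ell_ib_t/2)$, where $\vv y$ runs over the points of $S_i$ in $[0,1/\ell_i)^m$. The number of balls is at most $N_t^m\le K(P)\le K(|\vv q|)$, and $T_{\vv q}\subset(-1,2)^m$. Every target that is not defined at some stage $t$ is taken to be empty.

\bigskip

\noindent\textbf{The limsup set\,:} Let $\vv x\in\T^m$ be the first row of $\vv X$. By the invariance of the $S_i$, (\ref{e:main}) is soluble with some $\vv q$ of stage $t$ precisely when $\vv x\in\Delta(S,b_t/2)$. This holds at every stage if $\vv x$ belongs to $W_\infty:=\bigcap_tW_t$. For such $\vv x$, represented in $[\frac14,\frac34]^m$, each coordinate of $-\vv p$ lies in $(\frac14\ell_i-2,\frac34\ell_i+1)\subset(0,\ell_i)$ and is therefore coprime to $\ell_i$. Let $Z$ be the set of $\vv x$ that are within $b_t/2$ of an unselected point of stage $t$ for infinitely many $t$. As the $W_t$ are nested, in all three cases
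\begin{equation}\label{e:sand}
W_\infty\times\T^{k-m}\ \subset\ \anyA\ \subset\ (W_\infty\cup Z)\times\T^{k-m}.
\end{equation}

\bigskip

\noindent\textbf{Its measure\,:} The product of a cube of side $b\le1$ with $\T^{k-m}$ is covered by $O(b^{m-k})$ balls of radius $b$, and $b^{m-k}b^s=b^\sigma$. So (\ref{e:waste}), (\ref{e:size}) and the convergence of $\sum\eta_t$ give
$$
\cH^s(Z\times\T^{k-m})=0\qquad\text{and}\qquad\cH^s(W_\infty\times\T^{k-m})<\infty .
$$
It follows that $\cH^s(\anyA)<\cH^s(\T^k)$. For $s<k$ this is because $\cH^s(\T^k)=\infty$, and for $s=k$ it is because $W_\infty\subset W_0$.

For the lower bound, let $\mu$ be the probability measure on $W_\infty$ that gives mass $1/R_t$ to each cube of $W_t$. A ball of radius $r\in[b_t,b_{t-1})$ meets $O(1+(rN_t)^m)$ of these cubes. By (\ref{e:size}) and $M_t\gg(b_{t-1}N_t)^m$, its mass is
$$
\ll\frac1{R_t}+\frac1{R_{t-1}}\Big(\frac r{b_{t-1}}\Big)^m\ll b_t^\sigma+b_{t-1}^\sigma\Big(\frac r{b_{t-1}}\Big)^m\ll r^\sigma .
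$$
The product of $\mu$ with Lebesgue measure on $\T^{k-m}$ thus gives mass $O(r^s)$ to every ball of radius $r$. By (\ref{e:sand}) and the mass distribution principle, $\cH^s(\anyA)>0$. Hence (i) fails. \eop

\section{Further results and questions}\label{s:further}

\noindent\textbf{Small exponents.} The range of $s$ in Theorem~\ref{t2} cannot be enlarged.

\begin{corollary}
If $0<s\le m(n-1)$, then $\cH^s(\anyA)\in\{0,\infty\}$ for every family of targets, tame or not.
\end{corollary}

\pf If only finitely many targets are non-empty, then $\anyA$ is empty. Otherwise, replace each non-empty target by a ball of radius at most $1$ inside it. The new family is tame. Suppose that $T_{\vv q}\ne\emptyset$ and $q_i\ne0$. For any admissible $\vv p$ we can solve (\ref{e:main}) for the $i$th row of $\vv X$, whatever the other rows are. So deleting that row maps $A^\circ(\vv q)$ onto $\T^{k-m}$, and $\cH^s_\infty(A^\circ(\vv q))\ge\cH^s_\infty(\T^{k-m})>0$. The series in Theorem~\ref{t1} therefore diverges. \eop

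\medskip

\noindent\textbf{Countable intersections.} Two sets of infinite $\cH^f$-measure in every ball may well be disjoint. This cannot happen for the sets of Theorem~\ref{t1}. Lemma~\ref{l:mtp} applies to any countable collection of open sets, so it can be applied to the sets $O_J$ of countably many families at once. With the reduction at the start of \S3, Theorem~\ref{t3} gives the following.

\begin{corollary}
Let $f$ be a dimension function and let $\cT_1,\cT_2,\dots$ be tame families with $\cH^f(\cA^\circ_{n,m}(\cT_i))>0$ for each $i$. Then $\bigcap_i\cA^\circ_{n,m}(\cT_i)$ has full $\cH^f$-measure in every ball.
\end{corollary}

\medskip

\noindent\textbf{Other conditions on the numerators.} Fix $c>0$. For each $\vv q$ and each prime $\ell\mid\gcd(\vv q)$, forbid an arbitrary set of at most $c\,\ell^{m-1}$ classes of $\vv p$ modulo $\ell$. Lemma~\ref{l:inv} then holds with $c/z$ in place of $m/z$, and Theorem~\ref{t1} follows as before on taking $z$ large enough. For $n=m=1$ this includes the shifted coprimality conditions $\gcd(bp+a,q)=1$, where $\gcd(a,b)=1$.

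\bigskip

\noindent\textbf{The size of the blocks.} Theorem~\ref{t1} reduces the measure of $\anyA$ to the size of the finite unions $E_j^\circ$, but it does not evaluate them. For balls without coprimality, it is natural to ask whether the homogeneous case is extremal.

\begin{question}
Let $n=m=1$ and $T_q=(\gamma_q-\psi(q),\gamma_q+\psi(q))$ for $q\in\N$, with no coprimality condition. Is $|E_j|$ always at least an absolute positive constant times its value when all $\gamma_q$ vanish?
\end{question}

\noindent By Theorem~\ref{t1} and \cite{KM}, a positive answer would settle the weak Duffin--Schaeffer conjecture with a moving target \cite[Question~1]{HR}.

\bigskip

\noindent\textbf{Algebraic numbers.} Our argument needs the translation groups $G_{\vv a}$, which have no counterpart in approximation by algebraic numbers. Questions~6 and~7 of \cite{BV08} are therefore not answered here.

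\end{document}
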